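# Asymptotic Stability of Ground States of Arbitrary Charge for the Maxwell–Schrödinger System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Maxwell–Schrödinger system in space dimension 3 in a static external potential, which may have an attractive Coulomb tail of charge $Z\ge 0$. For any charge $N>Z$, however large, and for a generic potential binding that charge, we prove that the ground state is asymptotically stable in the energy space. Every solution of nearly minimal energy converges locally to a ground state, and the rest of the wave function disperses in time average. No symmetry, no decay of the data and no Fermi golden rule are assumed. We first show that asymptotic stability holds whenever the linearized system has no periodic solution of finite energy. We then show by a homogenization argument that such solutions are generically absent.

AMS Classification: Primary 35Q40. Secondary 35B35, 35B40, 35P25.

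Key words: Maxwell–Schrödinger system, asymptotic stability, radiation damping, embedded eigenvalues.

## 1 Introduction

The subject of this paper is the large time behaviour of the Maxwell–Schrödinger (MS) system in $\mathbb R^{3+1}$, in the Coulomb gauge and in a static external potential $V$:
$$i\partial_tu=-\tfrac12\Delta_Au+\big(V+g(|u|^2)\big)u,\qquad \Box A=PJ,\qquad \nabla\cdot A=0. \tag{1.1}$$
Here $\nabla_A=\nabla-iA$, $\Delta_A=\nabla_A^2$, $g(\rho)=(4\pi|x|)^{-1}*\rho$, $J=\operatorname{Im}\bar u\nabla_Au$, and $P$ is the orthogonal projection onto divergence free fields. The fields $E=-\nabla g(|u|^2)-\partial_tA$ and $B=\nabla\times A$ satisfy
$$\partial_tE=\nabla\times B-J,\quad \partial_tB=-\nabla\times E,\quad \nabla\cdot E=|u|^2,\quad\nabla\cdot B=0. \tag{1.2}$$
The charge is $\|u\|_2^2$ and the energy is
$$\mathcal E=\tfrac12\|\nabla_Au\|_2^2+\int V|u|^2+\tfrac12\|E\|_2^2+\tfrac12\|B\|_2^2 .$$

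For $V=0$ the Cauchy problem was solved in [11, 22, 3]. Modified wave operators were constructed for small data in [27, 23] and for large data in [10, 18]. As an intermediate step, Ginibre and Velo [9] studied the Schrödinger equation in a free magnetic field. Those works concern solutions which disperse completely.

When $V$ is attractive, (1.1) also has stationary states [4, 6], and a theory of scattering must explain how solutions settle down to them. Komech [13] conjectured that every finite energy solution converges locally to a stationary state, the excess energy being radiated. This would be the mathematical form of Bohr's transitions. Relaxation of this kind is known for a classical extended charge [14], and for an effective resonance equation associated with a related mean field model [5]. For the Hartree equation there are time averaged bounds on the trapped charge [16]. We have found no result on convergence to a nonzero stationary state for (1.1) in the literature.

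We prove such convergence near the ground state, in the regime where the self-interaction is not small. For $Z\ge0$, let $\mathcal V_Z$ be the set of real smooth potentials such that
$$\sup_x\ \langle x\rangle^{2+|\gamma|}\,\big|\partial^\gamma\big(V+Z(4\pi\langle x\rangle)^{-1}\big)\big|<\infty\quad\text{for every multiindex }\gamma .$$
These seminorms make $\mathcal V_Z$ a complete metric space. It contains the potentials of smeared nuclei of total charge $Z$, and $\mathcal V_0$ contains all Schwartz potentials. A *ground state of charge $N$* is a positive $Q\in H^2$ with $\|Q\|_2^2=N$ and
$$hQ=0,\qquad h=-\tfrac12\Delta+W-\lambda,\qquad W=V+g(Q^2),\qquad\lambda<0. \tag{1.3}$$
Then $(e^{-i\lambda t}Q,0)$ solves (1.1). We denote its energy by $\mathcal E(Q)$.

Throughout the paper we fix $N>Z\geq0$ and we let $\mathcal O$ be the set of $V\in\mathcal V_Z$ which have a ground state of charge $N$. That set is open (Lemma 2.1). It is not empty: take any $W$ with tail $(N-Z)(4\pi|x|)^{-1}$ and a negative eigenvalue, let $Q$ be its lowest eigenfunction with $\|Q\|_2^2=N$, and put $V=W-g(Q^2)$. For $s$ near $N$ we write $Q_s$ for the ground state of charge $s$, and $E_s=-\nabla g(Q_s^2)$.

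Finite energy solutions are defined in Section 3. They exist for all data of finite energy, and they include all regular solutions. The main result is the following.

**Proposition 1.1.** *There is a dense $G_\delta$ subset of $\mathcal O$ such that for every $V$ in that subset there is $\delta_0>0$ with the following property. Let $(u,A)$ be a finite energy solution with*
$$\big|\,\|u(0)\|_2^2-N\big|\le\delta,\qquad \mathcal E(0)\le\mathcal E(Q)+\delta,\qquad 0<\delta\le\delta_0. \tag{1.4}$$
*Then there are a number $N_+$ with $|N_+-N|\le C\delta^{1/4}$ and a real function $\theta(t)$ such that the following holds.*

*(1) As $t\to\infty$, $e^{i\theta(t)}u(t)\to Q_{N_+}$ weakly in $H^1$, hence strongly in $L^2_{loc}$, and $(E,B)(t)\to(E_{N_+},0)$ weakly in $L^2$.*

*(2) For every ball $O$,*
$$\lim_{t\to\infty}\int_t^{t+1}\Big(\|e^{i\theta}u-Q_{N_+}\|^2_{H^1(O)}+\|E-E_{N_+}\|^2_{L^2(O)}+\|B\|^2_{L^2(O)}\Big)dt'=0 .$$

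*(3) For $2<r<6$, $\ \displaystyle\lim_{T\to\infty}\frac1T\int_0^T\|e^{i\theta}u-Q_{N_+}\|_r\,dt=0$.*

Condition (1.4) holds for all data close to the ground state in the energy space.

The genericity assumption has a precise meaning. Linearize (1.1) at the ground state, in the gauge where the scalar potential is unperturbed. Look for a perturbation $e^{-i\lambda t}(p\cos\omega t+iq\sin\omega t)$ of $u$ and $\alpha\sin\omega t$ of $A$. This gives $L_\omega X=0$, where $X=(p,q,\alpha)$ and
$$L_\omega X=\begin{pmatrix}2(hp+\omega q)\\ 2(hq+\omega p)+2\alpha\cdot\nabla Q+Q\nabla\cdot\alpha\\ \nabla\times\nabla\times\alpha-\omega^2\alpha+Q^2\alpha-Q\nabla q+q\nabla Q\end{pmatrix}. \tag{1.5}$$
A *dark mode* of frequency $\omega>0$ is a nonzero real solution $X\in\dot H^1\times\dot H^1\times H^1$ of $L_\omega X=0$. It is an internal oscillation which emits nothing. For instance if $V$ is radial, any radial internal mode of the linearized Hartree equation is dark, because its current is a gradient. Proposition 1.1 follows from the next two statements.

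**Proposition 1.2.** *If $V\in\mathcal O$ has no dark mode, the conclusions of Proposition 1.1 hold for $V$.*

**Proposition 1.3.** *The potentials without dark mode form a dense $G_\delta$ subset of $\mathcal O$.*

We now describe the methods. Asymptotic stability by radiation damping has a long history for nonlinear wave and Schrödinger equations; see [25, 24] and the survey [7]. In the present problem both the matter and the field have long range interactions. Moreover a field of finite energy has none of the pointwise decay assumed in [9], so that the radiation cannot be treated as a perturbation of a free evolution.

We use instead a Morawetz inequality [20] for the total momentum of matter and field, in which the long range terms cancel or have the right sign. We apply it at a large scale, following the approach of Kowalczyk, Martel and Muñoz [15] and of Cuccagna and Maeda [8]. Since $Q$ is large, one coupling term is of top order, and we remove it by a normal form. The remaining terms are compact. We control them by a rigidity argument in the spirit of [19], applied here at each time frequency.

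Proposition 1.3 asserts the generic instability of embedded eigenvalues, as in [2]. The usual difficulty is to show that a Fermi golden rule does not vanish. Here we take the density $Q^2$ as the parameter and perturb it by small and fast oscillations. By the classical formula for laminates [21], this produces an anisotropic effective mass in an arbitrary direction. Persistence of a dark mode then forces a pointwise algebraic relation, which fails for suitable beams of radiation.

We do not prove the conjecture of [13] for arbitrary data, nor modified scattering for the dispersive part. The condition $N>Z$ makes the total potential repulsive at infinity. It covers negative ions and all short range wells, but not neutral or positively charged systems.

Section 2 collects notation and preliminary estimates, and Section 3 treats the Cauchy problem. Section 4 studies the linearized system, and Section 5 proves Proposition 1.3. Sections 6 and 7 contain the nonlinear estimates, from which Proposition 1.2 is derived in Section 8.

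## 2 Notation and preliminary estimates

We write $\|\cdot\|_r$ for the norm in $L^r(\mathbb R^3)$ and $\langle\cdot,\cdot\rangle$ for the scalar product in $L^2$, antilinear in the first factor. We put $\langle x\rangle=(1+|x|^2)^{1/2}$, $O_\rho=\{|x|<\rho\}$ and $\dot H^1=\{f\in L^6:\nabla f\in L^2\}$. The Schwartz space is $\mathcal S$, and $[f]_1$ is the mean of $f$ over $O_1$. For matrices, $S:S'=\sum S_{jk}S'_{jk}$. We use freely the diamagnetic inequality $|\nabla|f||\le|\nabla_Af|$.

**Lemma 2.1.** *Let $V\in\mathcal O$.*

*(1) One has $h\ge0$, and $\langle f,hf\rangle\ge c\|f\|_{H^1}^2$ for $f\perp Q$. For any state of finite energy,*
$$\mathcal E-\mathcal E(Q)-\lambda(\|u\|_2^2-N)=\langle u,(-\tfrac12\Delta_A+W-\lambda)u\rangle+\tfrac12\|E-E_N\|_2^2+\tfrac12\|B\|_2^2. \tag{2.1}$$
*In particular the ground state is unique.*

*(2) The set $\mathcal O$ is open. For $s$ near $N$ there is a ground state $Q_s$, with frequency $\lambda_s$. The pair $(Q_s,\lambda_s)\in\mathcal S\times\mathbb R$ is $C^1$ in $s$ and continuous in $V$. With $W_s=V+g(Q_s^2)$, one has locally uniformly in $(V,s)$*
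$$|W_s|\lesssim\langle x\rangle^{-1},\qquad -x\cdot\nabla W_s\ge c\langle x\rangle^{-1}\ \text{ for }|x|\ge\rho_0,\qquad |x\times\partial_sE_s|\lesssim\langle x\rangle^{-2}. \tag{2.2}$$

**Proof.** *Part (1).* The essential spectrum of $h$ is $[-\lambda,\infty)$. A positive eigenfunction belongs to the lowest eigenvalue, which is simple. This gives the first two statements. Identity (2.1) follows by expanding $\|E-E_N\|_2^2$ and using $\langle E,E_N\rangle=\int g(Q^2)|u|^2$. Its right hand side is nonnegative and vanishes only if $|u|=Q$, which gives uniqueness.

*Part (2).* The operator $h+2Qg(Q\,\cdot)$ is a positive definite compact perturbation of $h$, hence an isomorphism from $H^2$ to $L^2$. The implicit function theorem therefore applies to (1.3) together with the constraint on the charge. The solution remains the lowest eigenfunction because of the spectral gap. Since $\lambda<0$ and $W\to0$ at infinity, $Q_s$, $\partial_sQ_s$ and their space derivatives decay exponentially, locally uniformly in the parameters. The multipole expansion gives $-x\cdot\nabla W_s=(s-Z)(4\pi|x|)^{-1}+O(|x|^{-2})$ and the other two bounds in (2.2). ∎

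We next recover the potentials from the fields. For $G,B\in L^2$ define $A^B$ and $U^G$ by
$$A^B=A-[A]_1\ \text{ with }A=\nabla\times(-\Delta)^{-1}B,\qquad \nabla U^G=-(1-P)G-[PG]_1,\qquad\int Q^2U^G=0. \tag{2.3}$$

**Lemma 2.2.** *One has*
$$\|\langle x\rangle^{-4}A^B\|_{H^1}\lesssim\|\langle x\rangle^{-1}B\|_2,\qquad\|\langle x\rangle^{-4}U^G\|_{H^1}\lesssim\|\langle x\rangle^{-1}G\|_2 .$$
*Hence both maps are compact from $\langle x\rangle L^2$ to $\langle x\rangle^5L^2$.*

**Proof.** The weight $\langle x\rangle^{-2}$ belongs to the Muckenhoupt class $A_2$, so Calderón–Zygmund operators are bounded in $L^2(\langle x\rangle^{-2}dx)$ [26, Ch. V]. This bounds $\|\langle x\rangle^{-2}\nabla A^B\|_2$ and $\|\langle x\rangle^{-2}\nabla U^G\|_2$. We conclude by summing over dyadic $\rho\ge1$ the Poincaré inequality $\|f-[f]_1\|_{L^2(O_\rho)}\lesssim\rho^{3/2}\|\nabla f\|_{L^2(O_\rho)}$. ∎

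Finally we define the Morawetz multiplier. For $R\ge1$ let
$$m_R=\langle x/R\rangle^{-1},\qquad b=b_R=\beta x,\qquad\beta=2\int_1^\infty m_{\tau R}\,\tau^{-3}d\tau ,$$
and let $\Sigma(E,B)=\frac12(|E|^2+|B|^2)\,1-E\otimes E-B\otimes B$ be the Maxwell stress tensor.

**Lemma 2.3.** *One has $m_R\le\beta\le\min(1,2m_R)$. The matrix $\nabla b$ is symmetric. It has the eigenvalue $\beta$ on $x^\perp$ and an eigenvalue $\beta_1$ along $x$, with $cm_R^2\le\beta_1\le\beta$. Furthermore*
$$\nabla b:\Sigma(E,B)\ge cm_R^2(|E|^2+|B|^2),\qquad-\Delta\nabla\cdot b\ge cR^{-2}m_R^4 ,$$
*with $c>0$ independent of $R$.*

**Proof.** The matrix $\nabla(m_Rx)$ has eigenvalues $m_R^3,m_R,m_R$, and $-\Delta\nabla\cdot(m_Rx)=15R^{-2}m_R^7$. We integrate in $\tau$, using $m_R\le m_{\tau R}\le\tau m_R$, and $m_{\tau R}\ge2^{-1/2}$ for $\tau\ge1/m_R$. The bound for $\Sigma$ holds because $\frac12\operatorname{tr}\nabla b-\nabla b\ge\beta_1/2$. ∎

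## 3 The Cauchy problem at finite time

We begin with the momentum identity. Let $(A_0,A)$ be smooth potentials, with fields $E=-\nabla A_0-\partial_tA$ and $B=\nabla\times A$. For smooth decaying $f$ put
$$Sf=i\partial_tf+\tfrac12\Delta_Af-(V+A_0)f,\qquad J_f=\operatorname{Im}\bar f\nabla_Af,\qquad\Lambda=2b\cdot\nabla_A+\nabla\cdot b .$$
A standard computation gives
$$\frac d{dt}\int b\cdot J_f=\mathcal K(f)+\int b\cdot(|f|^2E+J_f\times B)+\operatorname{Re}\langle Sf,\Lambda f\rangle, \tag{3.1}$$
where
$$\mathcal K(f)=\int\Big(\nabla b:\operatorname{Re}(\nabla_Af\otimes\overline{\nabla_Af})-\tfrac14(\Delta\nabla\cdot b)|f|^2-(b\cdot\nabla V)|f|^2\Big).$$
Call a solution of (1.1) *regular* if $(u,A,\partial_tA)$ is continuous with values in $H^2\times H^2\times H^1$. Such a solution conserves the energy, and by (3.1) and (1.2) it satisfies
$$\frac d{dt}\int b\cdot(J+E\times B)=\mathcal W_R\equiv\mathcal K(u)+\int\nabla b:\Sigma(E,B). \tag{3.2}$$
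The integral on the left is bounded in terms of $R$, the charge and the energy.

**Definition 3.1.** A *finite energy solution* is a solution of (1.1) on $\mathbb R_+$ in the sense of distributions such that $(u,A,\partial_tA)$ is bounded and weakly continuous with values in $H^1\times\dot H^1\times L^2$, such that $\mathcal E(t)\le\mathcal E(0)$, and such that
$$\sup_{T>0}\int_0^T\mathcal W_R\,dt<\infty\qquad\text{for every }R\ge1. \tag{3.3}$$

For such a solution $\partial_tu\in L^\infty(\mathbb R_+,H^{-1})$. Hence the continuity equation, the conservation of charge and (1.2) all hold. Regular global solutions satisfy the definition.

**Proposition 3.1.** *Let $V\in\mathcal V_Z$. For all data $(u,A,\partial_tA)(0)\in H^1\times\dot H^1\times L^2$ with divergence free $A(0)$ and $\partial_tA(0)$, there is a finite energy solution.*

**Proof.** For $V=0$, data in $H^2\times H^2\times H^1$ generate a unique global regular solution, by [22, Theorems 1.1 and 1.2] or [3, Theorem 1]. The normalization used there differs from ours by a scaling.

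We approximate the data by regular data depending on $\tau>0$. We solve the system with $V=0$ between the times $k\tau$, and at those times we multiply $u$ by $e^{-i\tau V}$. This multiplication preserves $|u|$, $E$ and $B$. It replaces $J$ by $J-\tau|u|^2\nabla V$, and changes $\|\nabla_Au\|_2$ by $O(\tau)$. Thus $\mathcal E_0=\mathcal E-\int V|u|^2$ is bounded on bounded time intervals, uniformly in $\tau$.

By the equations and by Ascoli's theorem, a subsequence of the approximations $(u,A,\partial_tA)$ converges weakly in the energy space for each $t$ as $\tau\to0$. The convergence of $(u,A)$ is strong in $L^r_{loc}$ for $r<6$, locally uniformly in $t$. The limit solves (1.1).

The jump of $\mathcal E_0$ at time $k\tau$ is $-\tau\int J\cdot\nabla V+O(\tau^2)$. The sum of the jumps up to time $t$ therefore converges to
$$-\int_0^t\!\!\int J\cdot\nabla V=\int V|u(0)|^2-\int V|u(t)|^2 .$$
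By lower semicontinuity, $\mathcal E(t)\le\mathcal E(0)$. This computation also bounds the limit of $\mathcal E_0(t)$ along the approximations, uniformly in $t$.

Finally the approximations satisfy (3.2), with the term containing $V$ replaced by its Riemann sum. The terms of $\mathcal W_R$ containing $|u|^2$ converge. The other terms form a nonnegative quadratic form in $(\nabla_Au,E,B)$ by Lemma 2.3. Lower semicontinuity gives (3.3). ∎

## 4 The linearized system

In this section and the next all functions are real, $V\in\mathcal O$, and $I$ is a compact interval in $(0,\infty)$. The operator $L_\omega$ is formally symmetric.

If $L_\omega X=f=(f_1,f_2,f_3)$, then $2Qhq=q\Delta Q-Q\Delta q$ gives
$$\omega^2\nabla\cdot\alpha=Qf_2-\nabla\cdot f_3-2\omega Qp. \tag{4.1}$$
Moreover
$$\begin{aligned}(h\pm\omega)(p\pm q)&=\tfrac12(f_1\pm f_2)\mp(\alpha\cdot\nabla Q+\tfrac12Q\nabla\cdot\alpha),\\ (-\Delta-\omega^2)\alpha&=f_3-\nabla(\nabla\cdot\alpha)-Q^2\alpha+Q\nabla q-q\nabla Q.\end{aligned} \tag{4.2}$$
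After substitution of (4.1), this is an elliptic system with diagonal principal part. Its coupling terms have order at most one and coefficients in $\mathcal S$.

**Lemma 4.1.** *There is $\rho>0$ with the following property. If $\omega\in I$, $X\in\dot H^1\times\dot H^1\times H^1$ and $L_\omega X=f\in\mathcal S$, then $X\in\mathcal S$, and for all integers $k\ge0$*
$$\|\langle x\rangle^kX\|_{H^1}\le C_k\big(\|\langle x\rangle^{k+2}f\|_{H^2}+\|X\|_{L^2(O_\rho)}\big). \tag{4.3}$$

**Proof.** We first show that if $\varphi\in\dot H^1$ and $(-\frac12\Delta+W-\mu)\varphi=F$, with $\mu$ in a bounded subset of $\mathbb R$, then
$$\|\langle x\rangle^k\varphi\|_{H^1}\lesssim\|\langle x\rangle^{k+2}F\|_2+\|\langle x\rangle^{-2}\varphi\|_2. \tag{4.4}$$
For $0<\delta\le1$ let $\gamma=\big(\langle x\rangle/(1+\delta\langle x\rangle)\big)^{2k+2}$ and $d=\gamma x/\langle x\rangle$. The field $d$ is bounded and is the gradient of a convex function. We multiply the equation by $2d\cdot\nabla\varphi+(\nabla\cdot d)\varphi$, with a cutoff at infinity which can be removed because $\varphi\in\dot H^1$. The term containing $\mu$ drops out, and we obtain
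$$-\int\big(d\cdot\nabla W+\tfrac14\Delta\nabla\cdot d\big)\varphi^2\lesssim\int\gamma|F|(|\nabla\varphi|+|\varphi|).$$
By (2.2), $-d\cdot\nabla W\ge c\gamma\langle x\rangle^{-2}$ outside a ball, whereas $|\Delta\nabla\cdot d|\lesssim\gamma\langle x\rangle^{-3}$. The equation also gives
$$\int\gamma\langle x\rangle^{-2}|\nabla\varphi|^2\lesssim\int\gamma\langle x\rangle^{-2}(\varphi^2+F^2).$$
These bounds are uniform in $\delta$. The Schwarz inequality and the limit $\delta\to0$ give (4.4).

Next, if $\alpha\in L^2$ and $(-\Delta-\omega^2)\alpha=F$, then $\|\langle x\rangle^k\alpha\|_{H^1}\lesssim\|\langle x\rangle^{k+1}F\|_2$. Indeed $\hat F\in H^{k+1}$ must vanish on the sphere $|\xi|=\omega$, so that division by $|\xi|^2-\omega^2$ costs one derivative by Hardy's inequality (see [1, Section 3]).

We apply these two estimates to (4.2) and obtain
$$\|\langle x\rangle^kX\|_{H^1}\lesssim\|\langle x\rangle^{k+2}f\|_{H^2}+\|\langle x\rangle^{-2}X\|_{H^1}.$$
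For $k=0$, the part of the last norm outside a large ball is absorbed by the left hand side. The part inside is controlled by interior elliptic estimates. This gives (4.3) for $k=0$, and then for all $k$. Elliptic regularity gives $X\in\mathcal S$. ∎

Let $\mathcal D_\omega\subset\mathcal S$ be the space spanned by the dark modes of frequency $\omega$. We call *generalized mode* any smooth polynomially bounded solution of $L_\omega\Psi=0$. If $X\in\mathcal D_\omega$ and $X'=(p',q',\alpha')$ is a generalized mode of frequency $\omega'$, we put
$$[X,X']=\Pi+\omega\omega'\langle\alpha,\alpha'\rangle,\qquad\Pi=2\langle hp,p'\rangle=-2\omega\langle q,p'\rangle=-2\omega'\langle p,q'\rangle. \tag{4.5}$$
This is a scalar product on $\mathcal D_\omega$. Indeed $[X,X]=0$ implies $\alpha=0$ and $hp=0$, hence $q=0$, and then $p=0$ by (1.5).

Consider ground states $Q_j$ of potentials $V_j\in\mathcal O$. We say that they *converge* to $Q$ if the following holds:

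- $\lambda_j\to\lambda$, and (2.2) holds for $W_j$ uniformly in $j$;
- the derivatives of order at most 6 of $W_j-W$ tend to zero uniformly;
- the derivatives of order at most 6 of $\langle x\rangle^k(Q_j-Q)$ tend to zero uniformly, for every $k$.

This is the case if $V_j\to V$ in $\mathcal V_Z$.

**Lemma 4.2.** *(1) Dark modes of different frequencies are orthogonal for (4.5).*

*(2) Let $Q_j$ converge to $Q$, and let $X_j$ be dark modes for $Q_j$ with $\omega_j\in I$ and $[X_j,X_j]=1$. Then a subsequence converges to a dark mode for $Q$, in $C^2_{loc}$ and in $\langle x\rangle^{-k}L^2$ for every $k$.*

*(3) The number $d_I(V)=\sum_{\omega\in I}\dim\mathcal D_\omega$ is finite.*

**Proof.** *Part (1).* Pair the last two equations for $X$ with $(q',\alpha')$. The terms without $\omega$ give a symmetric bilinear form in $(X,X')$, whose value is thus $\omega^2\langle\alpha,\alpha'\rangle+(\omega/\omega')\Pi$. Exchanging $X$ and $X'$ and subtracting gives $(\omega^2-\omega'^2)[X,X']=0$.

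*Part (2).* The constants in Lemma 4.1 are uniform in $j$. Normalize $X_j$ in $L^2(O_\rho)$ instead. By (4.3) and interior estimates, a subsequence converges in the stated sense to a nonzero solution. By (4.5) the scalar products converge, so the two normalizations are comparable.

*Part (3).* By Part (2), there is no infinite orthonormal sequence of dark modes with frequencies in $I$. ∎

**Lemma 4.3.** *Let $\omega>0$. There are three generalized modes $\Psi_l=(p_l,q_l,\alpha_l)$ of frequency $\omega$, orthogonal to $\mathcal D_\omega$ for (4.5), and a point at which the three vectors $\nabla\times\alpha_l$ are linearly independent.*

**Proof.** By (4.3) and the usual compactness argument,
$$\operatorname{dist}_{L^2}(X,\mathcal D_\omega)\lesssim\|\langle x\rangle^2L_\omega X\|_{H^2}\qquad\text{for }X\in\mathcal S .$$
Let $f\in\mathcal S$ be orthogonal to $\mathcal D_\omega$ in $L^2$. The Hahn–Banach theorem yields $Y$ with $L_\omega Y=-f$ and $\|\langle x\rangle^{-2}Y\|_{H^{-2}}\lesssim\|f\|_2$. Interior estimates for (4.2) on unit balls show that $Y$ is smooth and that
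$$|Y(x)|+|\nabla Y(x)|\lesssim\langle x\rangle^2\|f\|_{H^4}. \tag{4.6}$$

Let $x_0$ lie on the third axis, and let $(e_l)$ be the canonical basis. Take $\phi\in C^\infty(S^2)$, nonnegative, nonzero, and vanishing within an angle $\pi/4$ of the poles. Put
$$\alpha_l^0(x)=\int_{S^2}\phi(\xi)\,(\xi\times e_l)\sin\big(\omega\xi\cdot(x-x_0)\big)\,d\xi .$$
These fields are divergence free and solve $(\Delta+\omega^2)\alpha=0$. They are bounded with all their derivatives, uniformly in $x_0$. The vectors
$$\nabla\times\alpha^0_l(x_0)=-\omega\int\phi(\xi)(1-\xi\otimes\xi)e_l\,d\xi$$
do not depend on $x_0$ and are linearly independent. By nonstationary phase, $\alpha^0_l$ and its derivatives are $O(|x_0|^{-k})$ on $\{|x|\le|x_0|/2\}$, for every $k$.

Let $X_l^0=(0,0,\alpha_l^0)$ and $f_l=L_\omega X_l^0=(0,2\alpha^0_l\cdot\nabla Q,Q^2\alpha_l^0)$. Then $f_l\in\mathcal S$, $f_l$ is orthogonal to $\mathcal D_\omega$ by symmetry, and $\|f_l\|_{H^4}=O(|x_0|^{-k})$. Let $Y_l$ be the corresponding solution in (4.6). Let $\Psi_l$ be $X_l^0+Y_l$ minus its projection onto $\mathcal D_\omega$. That projection is also $O(|x_0|^{-k})$, since $\mathcal D_\omega\subset\mathcal S$. Hence $\nabla\times(\alpha_l-\alpha_l^0)(x_0)\to0$ as $|x_0|\to\infty$, which proves the lemma. ∎

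## 5 Generic absence of dark modes

We change variables so that the ground state enters the linearized system only through its density, and linearly. Put
$$n=Q^2,\qquad\nu=p/Q,\qquad\sigma=q/Q,\qquad w=\nabla\sigma-\alpha .$$
Then $L_\omega X=0$ becomes
$$\nabla\cdot(n\nabla\nu)=2\omega n\sigma,\qquad\nabla\cdot(nw)=2\omega n\nu,\qquad\nabla\times\nabla\times\alpha-\omega^2\alpha=nw. \tag{5.1}$$
The bilinear form of $L_\omega$ is $\int n\Theta_\omega+\int\big((\nabla\times\alpha)\cdot(\nabla\times\alpha')-\omega^2\alpha\cdot\alpha'\big)$, where
$$\Theta_\omega(X,X')=\nabla\nu\cdot\nabla\nu'+w\cdot w'+2\omega(\nu\sigma'+\sigma\nu').$$
From (5.1) we get $\nabla\cdot\alpha=-2n\nu/\omega$. Hence $Y=(\nu,\sigma,\alpha)$ solves
$$\begin{aligned}\Delta\nu&=-\nabla\ln n\cdot\nabla\nu+2\omega\sigma,\\ \Delta\sigma&=-\nabla\ln n\cdot w+2(\omega-n/\omega)\nu,\\ \Delta\alpha&=-(2/\omega)\nabla(n\nu)-\omega^2\alpha-nw.\end{aligned} \tag{5.2}$$
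We write this as $\Delta Y=\mathcal B_{n,\omega}Y$, with $\mathcal B_{n,\omega}$ of first order. By unique continuation for the inequality $|\Delta Y|\le C(|Y|+|\nabla Y|)$ [12, Section 17.2], a solution which vanishes on an open set vanishes identically.

**Proof of Proposition 1.3.** For $I=[1/k,k]$, the set $\{V\in\mathcal O:d_I(V)\ge1\}$ is closed in $\mathcal O$ by Lemma 4.2. By Baire's theorem it suffices to show that it has empty interior.

Suppose that it contains a nonempty open set $\mathcal U$. Choose $V\in\mathcal U$ at which $d_I$ attains its minimum $d$ over $\mathcal U$, and fix $\omega\in I$ with $\mathcal D_\omega\ne\{0\}$. We shall prove that
$$(e\cdot\nabla\nu)(e\cdot\nabla\nu')+(e\cdot w)(e\cdot w')=0\quad\text{on }\mathbb R^3 \tag{5.3}$$
for all $e\in\mathbb R^3$, all $X\in\mathcal D_\omega$, and all generalized modes $\Psi$ of frequency $\omega$ orthogonal to $\mathcal D_\omega$. Primes refer to $\Psi$. We then show that (5.3) is impossible.

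*Step 1. The perturbation.* Fix a point of $\mathbb R^3$ and a ball $O$ around it. By Poincaré's inequality we can take $O$ so small that $\Delta-\mathcal B_{n,\omega'}$ is uniformly invertible from $H^1_0(O)$ to $H^{-1}(O)$ for $\omega'\in I$. Let $\chi\in C_0^\infty(O)$ and $|e|=1$. Put
$$\phi_j=(jn)^{-1}\,e\cdot\nabla\big(n\chi\sin(je\cdot x)\big)=\chi\cos(je\cdot x)+O(1/j),\qquad n_j=n(1+\varepsilon_j\phi_j),\qquad\varepsilon_j=j^{-m}.$$
Then $\int n_j=N$, and $Q_j=n_j^{1/2}$ is the ground state, with the same $\lambda$, of the potential
$$V_j=\lambda+\Delta Q_j/(2Q_j)-g(n_j)\in\mathcal V_Z .$$
A neighbourhood of $V$ restricts only finitely many seminorms. We can therefore fix $m\ge10$ such that $V_j\in\mathcal U$ for large $j$. Since $Q_j=Q$ and $W_j=W$ outside $O$, the $Q_j$ converge to $Q$ in the sense of Section 4.

By minimality, $V_j$ has at least $d$ orthonormal dark modes with frequencies in $I$. By Lemma 4.2, along a subsequence $d$ of them converge to $d$ orthonormal dark modes of $V$. The limits which have frequency $\omega$ thus form a basis of $\mathcal D_\omega$.

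Let $X$ be an element of that basis, and let $X_j\to X$ be the corresponding modes, with frequencies $\omega_j\to\omega$. Let $Y_j=(\nu_j,\sigma_j,\alpha_j)$ be their expression in the variables (5.1) relative to $n_j$. Let $\Psi$ be any generalized mode of $V$ of frequency $\omega$.

We pair the equations (5.1) for $(n_j,\omega_j,Y_j)$ with $(\nu',\sigma',\alpha')$, we pair those for $(n,\omega,\Psi)$ with $Y_j$, and we subtract. The integrations by parts are legitimate because $X_j\in\mathcal S$ and $n_j=n$ outside $O$. By (4.5) and the weighted convergence in Lemma 4.2, we obtain
$$\int(n_j-n)\,\Theta_{\omega_j}(Y_j,\Psi)=\frac2\omega(\omega_j-\omega)\big([X,\Psi]+o(1)\big). \tag{5.4}$$

*Step 2. Homogenization.* We claim that
$$\lim_{j\to\infty}\varepsilon_j^{-2}\int(n_j-n)\,\Theta_{\omega_j}(Y_j,\Psi)=-\frac12\int n\chi^2\big((e\cdot\nabla\nu)(e\cdot\nabla\nu')+(e\cdot w)(e\cdot w')\big). \tag{5.5}$$

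Let $Y_j^\flat$ solve $\Delta Y_j^\flat=\mathcal B_{n,\omega_j}Y_j^\flat$ in $O$, with $Y_j^\flat-Y_j\in H_0^1(O)$. These functions are bounded in $H^1(O)$, hence in every $C^k$ norm on the support of $\chi$. Since $\phi_j$ oscillates, their contribution to the integral in (5.5) is $O(j^{-k})$ for every $k$.

The remainder $\zeta_j=\varepsilon_j^{-1}(Y_j-Y_j^\flat)\in H^1_0(O)$ solves
$$(\Delta-\mathcal B_{n,\omega_j})\zeta_j=\varepsilon_j^{-1}(\mathcal B_{n_j,\omega_j}-\mathcal B_{n,\omega_j})Y_j .$$
We have $Y_j\to Y$ in $C^2(\overline O)$, and $\phi_j$ is bounded and tends weakly to zero. So the right hand side tends weakly to zero in $H^{-1}(O)$. Hence $\zeta_j\to0$ weakly in $H_0^1$ and strongly in $L^2$, and $\mathcal B_{n,\omega_j}\zeta_j\to0$ strongly in $H^{-1}$. By (5.2), the first two components of $\zeta_j$ satisfy
$$\Delta\zeta_j^\nu=-\nabla\cdot(\phi_j\nabla\nu)+o(1),\qquad\Delta\zeta_j^\sigma=-\nabla\cdot(\phi_jw)+o(1)\qquad\text{in }H^{-1}(O).$$
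The functions $-j^{-1}\chi\sin(je\cdot x)\,e\cdot\nabla\nu$ and $-j^{-1}\chi\sin(je\cdot x)\,e\cdot w$ satisfy the same relations. Therefore, in $L^2(O)$,
$$\nabla\zeta_j^\nu=-\phi_j(e\cdot\nabla\nu)e+o(1),\qquad\nabla\zeta_j^\sigma-\zeta_j^\alpha=-\phi_j(e\cdot w)e+o(1).$$
We substitute this into $\int n\phi_j\Theta_{\omega_j}(\zeta_j,\Psi)$ and use that $\phi_j^2\to\chi^2/2$ weakly. This proves (5.5).

Taking $\Psi=X$ in (5.4) and (5.5) gives $\omega_j-\omega=O(\varepsilon_j^2)$. If now $\Psi$ is orthogonal to $\mathcal D_\omega$, the right hand side of (5.4) is $o(\varepsilon_j^2)$, so the right hand side of (5.5) vanishes. This holds for $X$ in a basis of $\mathcal D_\omega$, hence for all $X\in\mathcal D_\omega$. The point, $\chi$ and $e$ were arbitrary, and (5.3) follows.

*Step 3. The contradiction.* Fix $X\in\mathcal D_\omega$, $X\neq0$. We show that every open set $O$ contains a point where $\nabla\times\alpha'=-\nabla\times w'$ lies in a plane independent of $\Psi$, for all $\Psi$ as in (5.3). We regard (5.3) as an identity between products of linear forms in $e$. We shrink $O$ whenever necessary.

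(a) Suppose that $\nabla\nu\times w\ne0$ on $O$. Unique factorization gives $w'=\kappa\nabla\nu$ for a smooth function $\kappa$. Hence $\nabla\times w'=\nabla\kappa\times\nabla\nu$ is orthogonal to $\nabla\nu$.

(b) Suppose that $\nabla\nu=0$ on $O$. If also $w=0$ on $O$, then (5.1) gives $\sigma=\nu=0$ and then $\alpha=0$ on $O$. This is excluded by unique continuation. So we may assume $w\neq0$ on $O$, and then $w'=0$ on $O$.

(c) Otherwise we may assume $\nabla\nu\ne0$ and $w=\tau\nabla\nu$ on $O$. The function $\tau$ does not vanish identically, since $w=0$ implies $\nu=0$ by (5.1). So we may assume $\tau\ne0$ on $O$. Now (5.3) gives $\tau w'=-\nabla\nu'$, and hence $\tau\nabla\times w'=-\nabla\tau\times w'$. If $\tau$ is constant on $O$, then $\nabla\times w'=0$. If not, $\nabla\times w'$ is orthogonal to $\nabla\tau$ at any point where $\nabla\tau\ne0$.

For the three modes of Lemma 4.3, the determinant of the vectors $\nabla\times\alpha_l$ thus vanishes on a dense set, hence everywhere. This contradicts that lemma. ∎

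## 6 Modulation and virial estimate

From now on $V\in\mathcal O$ is fixed, $(u,A)$ is a finite energy solution satisfying (1.4), and $\varepsilon=\delta^{1/4}$ is small. Constants written $C$, $c$ or $\lesssim$ depend only on $V$ and $N$. Constants $C_R$ may also depend on $R$. Constants $K_R$ may depend on $R$ and on the solution, but not on time.

We first record orbital stability. By (2.1), $\|E-E_N\|_2+\|B\|_2\lesssim\varepsilon^2$, hence $\|A\|_6\lesssim\varepsilon^2$ and $\|u\|_{H^1}\lesssim1$. Removing $A$ from the first term on the right of (2.1) costs $O(\|A\|_6)$, so that $\langle u,hu\rangle\lesssim\varepsilon^2$. By Lemma 2.1 and the conservation of charge, $u(t)$ stays within $C\varepsilon$ of the circle $\{e^{i\gamma}Q\}$ in $H^1$.

Let $a(t)=[A(t)]_1$, so that $|a|\lesssim\varepsilon$. We make the gauge transformation
$$v=e^{i\theta(t)-ia(t)\cdot x}u ,$$
with $\theta$ chosen so that $\langle Q,v\rangle>0$. Since $\langle Q,\partial_sQ_s\rangle=1/2$ at $s=N$, we can define $s(t)$ by $\langle Q,Q_s\rangle=\langle Q,v\rangle$. The functions $a,\theta,s$ are Lipschitz. We put
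$$\eta=\eta_1+i\eta_2=v-Q_s,\qquad G=E-E_s ,$$
with $\eta_1,\eta_2$ real. Then
$$\langle Q,\eta\rangle=0,\qquad|s-N|+\|\eta\|_{H^1}+\|G\|_2+\|B\|_2\lesssim\varepsilon. \tag{6.1}$$

In the new gauge the vector potential is $A^B$, and we write $D=\nabla-iA^B$. Since $\partial_tA=-PG$, it follows from (2.3) that the scalar potential is $g(Q_s^2)-\lambda_s+U^G+\mu$ for some real $\mu(t)$. With
$$h_s=-\tfrac12\Delta+W_s-\lambda_s,\qquad M=iA^B\cdot\nabla+\tfrac12|A^B|^2+U^G,$$
the Schrödinger equation becomes
$$i\partial_t\eta+i\dot s\,\partial_sQ_s=h_s\eta+(M+\mu)(Q_s+\eta). \tag{6.2}$$
The current is
$$J=Q_s\nabla\eta_2-\eta_2\nabla Q_s-Q_s^2A^B-2Q_s\eta_1A^B+J_\eta,\qquad J_\eta=\operatorname{Im}\bar\eta D\eta. \tag{6.3}$$

We measure the perturbation by three quantities:
$$\begin{aligned}\mathcal N&=\int m_R^2\big(|D\eta|^2+|G|^2+|B|^2\big)+R^{-2}\int m_R^4|\eta|^2,\\ \mathcal P&=\int m_R\big(|D_\perp\eta|^2+\langle x\rangle^{-1}|\eta|^2\big),\\ \kappa&=\|\langle x\rangle^{-5}(\eta,A^B,U^G)\|_2 .\end{aligned}$$
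Here $D_\perp$ is the component of $D$ orthogonal to $x$. Note that $\mathcal N\lesssim\varepsilon^2$.

**Lemma 6.1.** *Uniformly in $R\ge1$,*
$$\|\langle x\rangle^{-1}m_R\eta\|_2+\|\langle x\rangle^{-2}\eta\|_{H^1}+\|\langle x\rangle^{-1}(G,B)\|_2+\|\langle x\rangle^{-4}(A^B,U^G)\|_{H^1}\lesssim\mathcal N^{1/2}, \tag{6.4}$$
$$\|\langle x\rangle^{-10}M\eta\|_{3/2}+\|\langle x\rangle^{-8}|A^B|^2\|_2+\|\langle x\rangle^{-6}A^B\eta\|_2+|\dot s|+|\mu|\lesssim\varepsilon\mathcal N^{1/2}. \tag{6.5}$$

**Proof.** Apply the Hardy and Sobolev inequalities to $m_R|\eta|$, using $|\nabla m_R|\le R^{-1}m_R^2$. This gives $\|\langle x\rangle^{-1}m_R\eta\|_2+\|m_R\eta\|_6\lesssim\mathcal N^{1/2}$. Since $\langle x\rangle^{-1}\le m_R$, $A^B=A-a$ and $\|A\|_6+|a|\lesssim\varepsilon$, the bound for $\langle x\rangle^{-2}\nabla\eta$ follows. Lemma 2.2 completes the proof of (6.4).

The first three bounds in (6.5) follow from (6.4) by the Hölder and Sobolev inequalities. For the last two we pair (6.2) with $Q$. The terms linear in the perturbation vanish, because $hQ=0$, $\int QA^B\cdot\nabla Q=0$ and $\int Q^2U^G=0$. Hence
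$$i\dot s\langle Q,\partial_sQ_s\rangle-\mu\langle Q,v\rangle=O(\varepsilon\mathcal N^{1/2}).$$
Both scalar products are real and bounded below, which gives the result. ∎

**Proposition 6.1.** *There is a constant $C_1$ such that for small $\varepsilon$, all $R\ge1$ and all $T>0$,*
$$\int_0^T(\mathcal N+\mathcal P)\,dt\le K_R+C_1\int_0^T\kappa^2\,dt. \tag{6.6}$$

**Proof.** We subtract from the total momentum the part which involves the ground state, namely the bounded function
$$\mathcal C=\int b\cdot\big(J-J_\eta+E_s\times B\big).$$
We use (3.1) in the new gauge for $f=v$ and for $f=\eta$. We have $Sv=0$, so that $S\eta=-SQ_s$, and
$$SQ_s=i\dot s\,\partial_sQ_s-(M+\mu)Q_s .$$
Subtracting the two identities gives
$$\frac d{dt}\int b\cdot(J-J_\eta)=\mathcal K(v)-\mathcal K(\eta)+\int b\cdot\big((|v|^2-|\eta|^2)E+(J-J_\eta)\times B\big)+\operatorname{Re}\langle SQ_s,\Lambda\eta\rangle .$$
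This holds for finite energy solutions. Indeed every term of the difference contains a factor $Q_s$ or one of its derivatives. If we mollify $v$ and the potentials in space and time, all those terms converge. The additional term $\operatorname{Re}\langle Sv,\Lambda Q_s\rangle$ tends to zero by the duality of $H^{-1}$ and $H^1$.

Similarly, from $\partial_tB=-\nabla\times G$, $\nabla\times E_s=0$ and $\nabla\cdot E_s=Q_s^2$,
$$\frac d{dt}\int b\cdot(E_s\times B)=\int\nabla b:\big(\Sigma(E,B)-\Sigma(G,B)\big)+\int b\cdot\big(\dot s\,\partial_sE_s\times B-|v|^2E_s-Q_s^2G\big).$$
Adding the two identities, and using $|v|^2-|\eta|^2-Q_s^2=2Q_s\eta_1$, we obtain
$$\begin{aligned}\mathcal W_R-\dot{\mathcal C}={}&\mathcal K(\eta)+\int\nabla b:\Sigma(G,B)+\int|\eta|^2\,b\cdot E_s\\&-\int b\cdot\Big(2Q_s\eta_1G+(J-J_\eta+\dot s\,\partial_sE_s)\times B\Big)-\operatorname{Re}\langle SQ_s,\Lambda\eta\rangle .\end{aligned} \tag{6.7}$$

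In the first line, $E_s-\nabla V=-\nabla W_s$. By Lemma 2.3 and (2.2), that line is bounded below by $c(\mathcal N+\mathcal P)-C\kappa^2$.

Call a term *acceptable* if it is $O(\kappa\mathcal N^{1/2}+\varepsilon\mathcal N)$ uniformly in $R$. We have $|b|\le|x|$ and $|\nabla b|\lesssim1$. By (2.2) we also have $\|m_R^{-1}b\times\partial_sE_s\|_2\lesssim1$. It then follows from (6.3) and Lemma 6.1 that the second line of (6.7) is acceptable, except for the term $-\mathcal X$, where
$$\mathcal X=\int\nabla(Q\eta_2)\cdot(B\times b).$$

This term is of top order and is not small. To treat it, we multiply the imaginary part of (6.2) by $Q$. This gives
$$(1-\tfrac12\Delta)(Q\eta_2)=\partial_t(Q\eta_1)+F,\qquad\|\langle x\rangle^2F\|_{H^{-1}}\lesssim\kappa+\varepsilon\mathcal N^{1/2}.$$
Here we have used Lemma 6.1 and the embedding $L^{3/2}\subset H^{-1}$. The commutator $\nabla Q\cdot\nabla\eta_2$ is bounded by $\kappa$ in that weighted $H^{-1}$ norm.

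The operator $\Gamma=(1-\frac12\Delta)^{-1}$ gains two derivatives in polynomially weighted Sobolev spaces. Using $\partial_tB=-\nabla\times G$, we obtain
$$\mathcal X=\frac d{dt}\int\nabla\Gamma(Q\eta_1)\cdot(B\times b)+\int\nabla\Gamma(Q\eta_1)\cdot\big((\nabla\times G)\times b\big)+\int\nabla\Gamma F\cdot(B\times b).$$
The first term is the derivative of a bounded function. After an integration by parts, the second is bounded by
$$C\|\langle x\rangle^2\Gamma(Q\eta_1)\|_{H^2}\|\langle x\rangle^{-1}G\|_2\lesssim\kappa\mathcal N^{1/2}.$$
The third is acceptable by the estimate of $F$.

We integrate (6.7) over $[0,T]$ and use (3.3). The acceptable terms are absorbed for small $\varepsilon$, which gives (6.6). ∎

## 7 Estimate of the lower order terms

In this section we assume that $V$ has no dark mode. For $\Xi=(\eta_1,\eta_2,G,B)$ define the linear operator
$$\mathcal L(\partial_t)\Xi=\begin{pmatrix}\partial_t\eta_1-h\eta_2-A^B\cdot\nabla Q\\ \partial_t\eta_2+h\eta_1+QU^G\\ \partial_tG-\nabla\times B+Q\nabla\eta_2-\eta_2\nabla Q-Q^2A^B\\ \partial_tB+\nabla\times G\\ \nabla\cdot G-2Q\eta_1\end{pmatrix}$$
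and the norm
$$\|\Xi\|_R^2=\|\langle x\rangle^{-2}\eta\|_{H^1}^2+\|\langle x\rangle^{-1}(G,B)\|_2^2+\int_{O_R}\big(|\nabla\eta|^2+\langle x\rangle^{-2}|\eta|^2+|G|^2+|B|^2\big).$$
The components of $\Xi$ may now be complex, and $\eta$ stands for the pair $(\eta_1,\eta_2)$. We define $\kappa(\Xi)$ as in Section 6.

**Lemma 7.1.** *For every $\delta_1>0$ there is $R\ge1$ such that*
$$\kappa(\Xi)^2\le\delta_1\|\Xi\|_R^2+R\,\|\mathcal L(-i\omega)\Xi\|^2_{H^{-2}(O_R)}$$
*for all $\omega\in\mathbb R$ and all $\Xi\in H^1\times H^1\times L^2\times L^2$ with $\langle Q,\eta_1\rangle=\langle Q,\eta_2\rangle=0$ and $\nabla\cdot B=0$.*

**Proof.** If not, there are $\omega_j$ and $\Xi_j$ with $\kappa(\Xi_j)=1$, $\|\Xi_j\|_j^2\le1/\delta_1$, and $\mathcal L(-i\omega_j)\Xi_j\to0$ in $H^{-2}_{loc}$. A subsequence converges weakly, in the weighted spaces, to some $\Xi$ with $\eta\in\dot H^1$ and $G,B\in L^2$. The limit satisfies the same constraints. By Lemma 2.2 and Rellich's theorem, $\kappa(\Xi)=1$. We show that $\Xi=0$, which is a contradiction.

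If $|\omega_j|\to\infty$, we divide the first four equations by $\omega_j$ and obtain $\Xi=0$. Otherwise we may assume that $\omega_j\to\omega$, and then $\mathcal L(-i\omega)\Xi=0$.

*Case $\omega\ne0$.* The fourth equation and (2.3) give $G=i\omega A^B-\nabla U^G$. Put
$$p=i\eta_1,\qquad q=\eta_2+i\omega^{-1}QU^G,\qquad\alpha=A^B+i\omega^{-1}\nabla U^G=G/(i\omega).$$
Then $p,q\in\dot H^1$. Also $\alpha\in H^1$, since $\alpha$, its curl and its divergence are in $L^2$. The first three equations become $L_\omega(p,q,\alpha)=0$. If $\omega<0$ we change the signs of $\omega$ and $p$. The real and imaginary parts of $(p,q,\alpha)$ vanish, because there is no dark mode. Hence $\eta_1=0$ and $G=0$, and then $B=0$ and $\eta_2=0$.

*Case $\omega=0$.* We may take $\Xi$ real. By Hardy's inequality $W\eta\in L^2$. Since $\lambda<0$, the first two equations imply $\eta\in H^2$.

Write $A^B=A-a$ with $A\in\dot H^1$ as in (2.3), and put $q=\eta_2+(a\cdot x)Q$. The first and third equations become
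$$hq+A\cdot\nabla Q=0,\qquad\nabla\times B=Q\nabla q-q\nabla Q-Q^2A .$$
We pair them with $2q$ and $A$ respectively, and add. Using $2\langle q,hq\rangle=\|Q\nabla(q/Q)\|_2^2$, we obtain
$$\|Q(\nabla(q/Q)-A)\|_2^2+\|B\|_2^2=0 .$$
Thus $B=0$ and $h\eta_2=0$, so that $\eta_2=0$ by orthogonality.

The last two equations give $G=-2\nabla g(Q\eta_1)$, so that $U^G-2g(Q\eta_1)$ is constant. Pairing the second equation with $\eta_1\perp Q$ gives
$$\langle\eta_1,h\eta_1\rangle+2\langle Q\eta_1,g(Q\eta_1)\rangle=0 .$$
Hence $\eta_1=0$ and $G=0$. ∎

**Proposition 7.1.** *There is $R\ge1$ such that, for $\varepsilon$ small enough,*
$$\int_0^\infty(\mathcal N+\mathcal P)\,dt<\infty. \tag{7.1}$$

**Proof.** Let $\Xi(t)$ be the perturbation of Section 6. Since $\|A^B\eta\|_{L^2(O_R)}\le C_R\varepsilon\mathcal N^{1/2}$, Lemma 6.1 gives $\|\Xi\|_R^2\le C_2\mathcal N$. The constant $C_2$ is independent of $R$, provided $\varepsilon$ is small in terms of $R$. We take $\delta_1=(4C_1C_2)^{-1}$, and we fix $R$ by Lemma 7.1.

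By (6.2), (6.3) and (1.2), each term of $\mathcal L(\partial_t)\Xi$ either contains $\dot s$ or $\mu$, or is at least quadratic in $(\eta,A^B,U^G,s-N)$ and contains one of $\eta,A^B,U^G$. By (6.1), Lemma 6.1 and the embedding $L^1(O_R)\subset H^{-2}(O_R)$,
$$\|\mathcal L(\partial_t)\Xi\|_{H^{-2}(O_R)}\le C_R\,\varepsilon\mathcal N^{1/2}.$$

Let $\vartheta(t)$ be supported in $[0,T]$ and equal to 1 on $[1,T-1]$, with $0\le\vartheta\le1$ and $|\dot\vartheta|\le1$. We apply Lemma 7.1 to the Fourier transform in time of $\vartheta\Xi$, and we integrate in $\omega$. All the norms involved are Hilbert norms, so Plancherel's theorem applies. The terms containing $\dot\vartheta$ and the two end intervals contribute a constant. Therefore
$$\int_0^T\kappa^2dt\le K_R+\big(\delta_1C_2+C_R\varepsilon^2\big)\int_0^T\mathcal N\,dt .$$
We substitute this into (6.6) and take $\varepsilon$ so small that $C_1C_R\varepsilon^2\le1/4$. Letting $T\to\infty$ gives (7.1). ∎

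## 8 Asymptotics for $(u,A)$

**Proof of Proposition 1.2.** *Part (1).* Pair $\eta$, $G$ or $B$ with a test function. The resulting function of time is Lipschitz by the equations, and it is square integrable by (7.1). Hence it tends to zero. By (6.1), $\eta\to0$ weakly in $H^1$ and $G,B\to0$ weakly in $L^2$. In particular $A\to0$ weakly in $\dot H^1$, so that $a(t)\to0$.

To see that $s(t)$ converges, note that $s+2\operatorname{Re}\langle Q_s,\eta\rangle=2\operatorname{Re}\langle Q_s,v\rangle-\|Q_s\|_2^2$. Since $Sv=0$,
$$\frac d{dt}\big(s+2\operatorname{Re}\langle Q_s,\eta\rangle\big)=-2\operatorname{Im}\langle SQ_s,\eta\rangle=O(\mathcal N)$$
by Lemma 6.1. The right hand side is integrable and $\langle Q_s,\eta\rangle\to0$. Thus $s(t)$ tends to a limit $N_+$, and $|N_+-N|\lesssim\varepsilon$. Part (1) now follows from
$$e^{i\theta}u=e^{ia\cdot x}(Q_s+\eta),\qquad E=E_s+G. \tag{8.1}$$

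*Part (2).* By (8.1) and (6.4), the integrand is bounded by $C_O(|a|^2+|s-N_+|^2+\mathcal N)$. The result follows from Part (1) and (7.1).

*Part (3).* We first derive a space-time bound of the type used in [17]. On the sphere $S_\rho$ of radius $\rho\ge1$, the two dimensional Gagliardo–Nirenberg inequality gives
$$\int_{S_\rho}|\eta|^4\lesssim\Big(\int_{S_\rho}|\eta|^2\Big)\int_{S_\rho}\big(|D_\perp\eta|^2+\rho^{-2}|\eta|^2\big).$$
The first factor is $O(\|\eta\|_{H^1}^2)$. Together with (6.4) for $|x|\le1$, this gives $\int\langle x\rangle^{-1}|\eta|^4\lesssim\mathcal N+\mathcal P$. By (7.1),
$$\int_0^\infty\!\!\int\langle x\rangle^{-1}|\eta|^4\,dx\,dt<\infty .$$
Consequently, for every fixed $\ell\geq1$,
$$\lim_{T\to\infty}\frac1T\int_0^T\!\!\int_{|x|\le\ell T}|\eta|^4\,dx\,dt=0 .$$

On the other hand $\|J\|_1$ is bounded. By the continuity equation, the charge in $\{|x|>\ell T\}$ at times $t\le T$ is at most $C/\ell+o(1)$ as $T\to\infty$. The same bound holds for the integral of $|\eta|^2$ over that region. Since $\eta$ is bounded in $L^6$, we can let $T\to\infty$ and then $\ell\to\infty$. We find that the time average of $\|\eta\|_4^4$ tends to zero. Interpolation with the bounds in $L^2$ and $L^6$, together with (8.1), proves Part (3). ∎

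Proposition 1.1 follows from Propositions 1.2 and 1.3.
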